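\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\low}{in}
\DeclareMathOperator{\trdeg}{trdeg}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Complete integrability of finite $W$-algebras}
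\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all classical and quantum finite $W$-algebras are completely
integrable. For any nilpotent element $f$ of a semisimple Lie algebra
$\mf g$, both algebras contain $\frac12(\dim\mf g^f+\rk\mf g)$ algebraically
independent commuting elements, which is the largest possible number.
We also show that the level sets of the Mishchenko-Fomenko system with a
regular shift are isotropic in every adjoint orbit. This gives a case-free
proof of Elashvili's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

An irreducible affine Poisson variety $X$ carries at most
$\dim X-\frac12\rk X$ independent functions in involution, where $\rk X$ is the
generic rank of the bracket. If this bound is attained by regular functions,
the corresponding Hamiltonian ODEs are integrable in the sense of Liouville,
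and we call the Poisson algebra $\mb C[X]$ \emph{completely integrable}.
A filtered quantization of $\mb C[X]$ is called completely integrable if it
contains the same number of commuting elements with independent symbols.

The basic example is a semisimple Lie algebra $\mf g\simeq\mf g^*$ with its
linear bracket. In \cite{MF78} Mishchenko and Fomenko showed that, for fixed
$a\in\mf g$, the coefficients of the powers of $z$ in
\begin{equation}\label{eq:shift}
P(x+za)\,,\qquad P\text{ an invariant polynomial on }\mf g\,,
\end{equation}
are in involution, and that they form a complete system for generic $a$.
Vinberg \cite{Vin91} asked whether they lift to commuting elements of
$U(\mf g)$. Such lifts were found by Rybnikov \cite{Ryb06} and by Feigin,
Frenkel and Toledano Laredo \cite{FFTL10}.

The algebras $\mb C[\mf g]$ and $U(\mf g)$ are the members with $f=0$ of a
family indexed by the nilpotent elements $f\in\mf g$. Let $\{e,h,f\}$ be an
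$\mf{sl}_2$-triple. The \emph{classical finite $W$-algebra} is the Poisson
algebra $\mb C[S]$ of functions on the Slodowy slice $S=f+\mf g^e$, and the
\emph{quantum finite $W$-algebra} $U(\mf g,f)$ is its quantization
\cite{Pre02,GG02}. For these algebras the number of integrals required is
\begin{equation}\label{eq:b}
b(f)=\tfrac12\big(\dim\mf g^f+\rk\mf g\big)\,.
\end{equation}

Integrability has been studied mostly for the affine counterparts of these
algebras. Drinfeld and Sokolov \cite{DS85} attached a hierarchy of
bi-Hamiltonian PDEs to the principal nilpotent element. After many
generalizations (see \cite{DSKV13}), De Sole, Jibladze, Kac and Valeri
\cite{DSJKV21} obtained such a hierarchy for all non-zero nilpotent orbits of
simple Lie algebras but seven. Integrability means there that the integrals in
involution are infinitely many. Whether they are sufficiently many can be
tested on the solutions which do not depend on the space variable. These
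solutions satisfy Hamiltonian ODEs on $S$, and the integrals of the hierarchy
become algebraic functions of the coefficients of $P(s+zE)$, $s\in S$, where
$f+E$ is the cyclic or quasi-cyclic element defining the hierarchy. In general
this falls far short of \eqref{eq:b}. For a cyclic element attached to the
minimal nilpotent of $\mf{sl}_n$ one gets at most $2n-2$ independent
functions, whereas $b(f)=n(n-1)/2$.

Complete systems are known for some classes of nilpotents. In type $A$ one has
the Gelfand-Tsetlin subalgebras, which come from the presentation of
$U(\mf g,f)$ by shifted Yangians \cite{BK06,FMO10}. Dinar \cite{Din20,Din21}
showed that the coefficients of $P(s+zE)$ suffice when $f$ is distinguished
and of semisimple type. Other Poisson pencils on particular slices have been
considered recently by Fang \cite{Fan26} and Panyushev \cite{Pan26}. As far as
we know, the problem was open for general $f$, already in the classical case.

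In this paper we solve it for all $\mf g$ and all $f$, including the seven
orbits left out in \cite{DSJKV21}. We prove the following.
\begin{enumerate}[(A)]
\item $\mb C[S]$ contains $b(f)$ algebraically independent polynomials in
involution. Moreover, every symplectic leaf of $S$ carries a complete system
of polynomials in involution (Theorem \ref{thm:classical}).
\item The hierarchies of \cite{DSJKV21} attached to cyclic elements restrict
to Liouville integrable systems on $S$ (Theorem \ref{thm:DS}).
\item $U(\mf g,f)$ contains $b(f)$ commuting elements with algebraically
independent symbols (Theorem \ref{thm:quantum}).
\end{enumerate}
The proofs do not use the classification of nilpotent orbits.

The construction is short. Restrict to $x\in S$ an arbitrary polynomial in the
coefficients of \eqref{eq:shift}, keeping $a$ as a variable, and take its
component of lowest conformal weight. The restrictions themselves need not
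commute, since $S$ is not a Poisson subvariety of $\mf g$. Our main observation
is that the error has too high a weight to affect the lowest components. Thus
every $a\in\mf g$ defines a Poisson commutative subalgebra of $\mb C[S]$.
Passing to lowest terms of integrals is an old device \cite{Zig82}. Lowest
terms of invariants on $S$, for the ordinary degree, were used in \cite{PPY07}
to study the Lie algebra $\mf g^f$, and limits of the systems \eqref{eq:shift}
were studied in \cite{Vin91}.

In order to count the independent integrals we need the system
\eqref{eq:shift} to be complete on the orbit of $f$. By a criterion of
Bolsinov \cite{Bol91}, for generic $a$ this is equivalent to Elashvili's
conjecture that $\mf g^f$ has index $\rk\mf g$. The conjecture was proved in
\cite{Yak06} for classical Lie algebras and checked by computer in \cite{dG08}
for the exceptional ones. The more conceptual proof in \cite{CM10} still
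treats seven rigid orbits by computer. We prove a stronger statement directly:
for \emph{every} regular $a$, \emph{every} level set of \eqref{eq:shift} is
isotropic in \emph{every} adjoint orbit (Theorem \ref{thm:isotropy}).
Completeness for all regular $a$ was known on regular and on closed orbits
\cite{PY20}. Our argument adapts the reduction to a Borel subgroup by which
Faltings \cite{Fal93} and Ginzburg \cite{Gin01} showed that the global
nilpotent cone is isotropic.

\smallskip

Section \ref{sec:2} contains the isotropy theorem and its consequences.
In Section \ref{sec:3} we collect two lemmas on transcendence degree.
In Section \ref{sec:4} we construct the classical systems and prove (A) and
(B). In Section \ref{sec:5} we carry out the construction in the quantum
setting and prove (C).

\smallskip

We work over $\mb C$. The word ``generic'' refers to a non-empty Zariski open
set.

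\section{Shifts of invariants. Isotropy of the level sets}\label{sec:2}

\subsection{Setup}

Let $\mf g$ be a semisimple Lie algebra of rank $r$, with adjoint group $G$ and
Killing form $(\cdot\,|\,\cdot)$. We identify $u\in\mf g$ with the linear
function $(u|\,\cdot)$. For $x\in\mf g$ put
$$
\omega_x(\xi,\eta)=(x|[\xi,\eta])\,,\qquad \xi,\eta\in\mf g\,.
$$
The kernel of this form is the centralizer $\mf g^x$. The Poisson bracket on
$\mb C[\mf g]$ is $\{F,F'\}(x)=\omega_x(\nabla F,\nabla F')$. Its symplectic
leaves are the adjoint orbits $\mc O$, with the forms
$\omega_{\mc O}([\xi,x],[\eta,x])=\omega_x(\xi,\eta)$.

Let $P_1,\dots,P_r$ be homogeneous generators of $\mb C[\mf g]^G$, of degrees
$n_1,\dots,n_r$, and let $\chi=(P_1,\dots,P_r):\mf g\to\mb C^r$. An element $x$
is \emph{regular} if $\dim\mf g^x=r$. By \cite{Kos63}, each fibre of $\chi$
contains exactly one regular orbit, and for regular $x$ the gradients
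$\nabla P_i(x)$ span $\mf g^x$.

Write
$$
P_i(x+za)=\sum_{k=0}^{n_i}P_{ik}(x,a)z^k\,,
$$
and let $\mc P\subset\mb C[\mf g\times\mf g]^G$ be the subalgebra generated by
all the $P_{ik}$. For a function $F(x,a)$ we denote by $\nabla F$ its gradient
with respect to $x$, and we put
$$
(L_\xi F)(x,a)=\frac{d}{dt}F(x,a+t[\xi,a])\Big|_{t=0}\,.
$$
Here $\xi\in\mf g$ is allowed to depend on $(x,a)$. The $G$-invariance of
$F\in\mc P$ reads
\begin{equation}\label{eq:inv}
\omega_x(\xi,\nabla F)=L_\xi F\,.
\end{equation}
Expanding $[x+za,\nabla P_i(x+za)]=0$ we get the Lenard-Magri relations
\begin{equation}\label{eq:LM}
[x,\nabla P_{ik}]+[a,\nabla P_{i,k-1}]=0\,,
\end{equation}
where $P_{ik}=0$ unless $0\leq k\leq n_i$. They give
$\omega_x(\nabla P_{ik},\nabla P_{jl})
=\omega_x(\nabla P_{i,k-1},\nabla P_{j,l+1})$, whence the involutivity theorem
of \cite{MF78}:
\begin{equation}\label{eq:MF}
\omega_x(\nabla F,\nabla F')=0\,,\qquad F,F'\in\mc P\,.
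\end{equation}
Let $\Lambda(x,a)\subset\mf g$ be the span of the $\nabla P_{ik}(x,a)$. The
differentials of the functions $P_{ik}(\cdot\,,a)$ along the orbit $Gx$ span,
at $x$, a space of dimension $\dim[x,\Lambda(x,a)]$. By \eqref{eq:MF} this
dimension is at most $\frac12\dim Gx$.

\subsection{The Grothendieck-Springer family}

Fix a Borel subgroup $B\subset G$, with Lie algebra $\mf b=\mf t\oplus\mf n_+$
and unipotent radical $N_+$. Consider the closed subvariety
$\widetilde{\mf g}=G\times^B\mf b$ of $\mf g\times G/B$, and the maps
$$
\mu:\widetilde{\mf g}\to\mf g\,,\ \ (g,y)\mapsto\Ad(g)y\,,
\qquad
\nu:\widetilde{\mf g}\to\mf t\,,\ \ (g,y)\mapsto y\bmod\mf n_+\,,
$$
see \cite[Ch.3]{CG97}. If $x$ is regular, $\tau\in\mf t$ and
$\chi(x)=\chi(\tau)$, then exactly one point of $\widetilde{\mf g}$ lies over
$(x,\tau)$. (By the Jordan decomposition, this reduces to the fact that a
regular nilpotent element lies in a unique Borel subalgebra.)

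A local section of $G\to G/B$ makes $g$ and $y$ regular functions on an open
subset of $\widetilde{\mf g}$, and defines there the $2$-form
$$
\varpi=-d\,(y|g^{-1}dg)\,.
$$
Replacing $g$ by $gb$, where $b$ takes values in $B$, adds to $(y|g^{-1}dg)$
the form $(\nu|b^{-1}db)$, which is closed on each fibre of $\nu$. Hence
$\varpi$ is well defined on each fibre of $\nu$. The following lemma is
standard.

\begin{lemma}\label{lem:springer}
Let $Y$ be a smooth variety and let $\psi:Y\to\nu^{-1}(\tau)$ be a morphism
such that $\mu\psi(Y)$ lies in one orbit $\mc O$. Then
$\psi^*\varpi=(\mu\psi)^*\omega_{\mc O}$.
\end{lemma}
\begin{proof}
Choose $x_0\in\mc O\cap\mf b$. Locally in the analytic topology we can write
$\mu\psi=\Ad(k)x_0$, with $k$ a holomorphic map to $G$. The flag $k^{-1}gB$
lies in a single Bruhat cell on a dense open set. There we may take $g=kn\dot w$,
where $n$ has values in $N_+$ and $\dot w\in G$ is constant. Then
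$y=\Ad(n\dot w)^{-1}x_0$, and
$$
(y|g^{-1}dg)=(x_0|k^{-1}dk)+(x_0|dn\,n^{-1})\,.
$$
The last term vanishes since $(\mf b|\mf n_+)=0$. By the Maurer-Cartan
equation, $-d(x_0|k^{-1}dk)=(\mu\psi)^*\omega_{\mc O}$.
\end{proof}

\subsection{The isotropy theorem}

\begin{theorem}\label{thm:isotropy}
Let $a\in\mf g$ be regular and let $\mc O$ be any adjoint orbit. Let
$Y\subset\mc O$ be a smooth irreducible locally closed subvariety on which all
the functions $P_{ik}(\cdot\,,a)$ are constant. Then $\omega_{\mc O}$ vanishes
on $Y$.
\end{theorem}
\begin{proof}
By assumption, the map $\mb C\to\mb C^r$, $z\mapsto\chi(x+za)$, is the same for
all $x\in Y$. Pull back along it the finite surjective map
$\chi:\mf t\to\mb C^r$, and normalize a component which dominates $\mb C$. We
get a smooth irreducible affine curve $C$, a finite surjective map
$z:C\to\mb C$, and a map $\tau:C\to\mf t$, such that
$$
\chi(x+z(p)a)=\chi(\tau(p))\,,\qquad x\in Y\,,\ p\in C\,.
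$$

Since $a$ is regular, so is $x+za$ for large $|z|$. Thus exactly one point of
$\widetilde{\mf g}$ lies over $(x+z(p)a,\tau(p))$ for generic $(x,p)$. In
characteristic zero this defines a rational map
$\psi:Y\times C\dashrightarrow\widetilde{\mf g}$. As $G/B$ is projective,
$\psi$ is regular outside a subset of codimension at least $2$, and such a
subset does not dominate $Y$. We may replace $Y$ by a dense open subset, and so
assume that $\psi$ is a morphism. For each $p\in C$ we then have a map
$\psi_p=\psi(\cdot\,,p):Y\to\nu^{-1}(\tau(p))$.

Fix $x\in Y$ and $v,v'\in T_xY\subset\mf g$. Then
$$
\Omega(p)=(\psi_p^*\varpi)(v,v')
$$
is a regular function on $C$. By Lemma \ref{lem:springer},
$\Omega(p)=\omega_{\mc O}(v,v')$ if $z(p)=0$.

Now let $z=z(p)$ be large. Translation by $za$ sends a neighbourhood of $x$ in
$Y$ to a set of regular elements with the same value of $\chi$, hence into one
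orbit. Therefore $v=[\xi,x+za]$ and $v'=[\xi',x+za]$ for some
$\xi,\xi'\in\mf g$. For any such choice, Lemma \ref{lem:springer} gives
$$
\Omega(p)=(x+za|[\xi,\xi'])=-(v|\xi')\,.
$$
The operator $\ad(a+z^{-1}x)$ has constant rank near $z=\infty$, this point
included. So the solution $z\xi'$ of $[z\xi',a+z^{-1}x]=v'$ can be chosen
bounded. Hence $\Omega(p)\to0$ as $z(p)\to\infty$. It follows that $\Omega$
extends to the smooth completion of $C$ and vanishes at the added points. Thus
$\Omega=0$, and $\omega_{\mc O}(v,v')=0$.
\end{proof}

\begin{corollary}\label{cor:complete}
\begin{enumerate}[(a)]
\item The equality $\dim[x,\Lambda(x,a)]=\frac12\dim Gx$ holds for every
regular $a$ and generic $x$ in any given orbit. It also holds for every
$x\in\mf g$ and generic $a$.
\item Let $Z\subset\mf g$ be closed, irreducible and $G$-stable, and let
$2\delta_Z$ be the largest dimension of an orbit in $Z$. Then the image of
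$\mc P$ in $\mb C[Z\times\mf g]$ has transcendence degree at least
$r+\dim\chi(Z)+\delta_Z$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{thm:isotropy}, the level sets of the $P_{ik}(\cdot\,,a)$ in
$\mc O$ have dimension at most $\frac12\dim\mc O$. This gives the first claim
of (a). By $G$-invariance, for every $x$ the equality then holds for some $a$,
and it is an open condition on $a$.

By (a), the open condition $\dim[x,\Lambda(x,a)]\geq\delta_Z$ holds at a
generic point of $Z\times\mf g$. At such a point the differentials of the
functions $P_i(x)$ and $P_i(a)$ span a space of dimension $\dim\chi(Z)+r$, and
they vanish along $Gx\times\{a\}$. The restrictions of the $dP_{ik}$ to
$Gx\times\{a\}$ contribute $\delta_Z$ further dimensions. This proves (b).
\end{proof}

Recall that the \emph{index} of a Lie algebra is the smallest dimension of a
stabilizer for its coadjoint action. We deduce Elashvili's conjecture by the
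linear algebra behind Bolsinov's criterion \cite{Bol91}.

\begin{corollary}
For every $x\in\mf g$, the Lie algebra $\mf g^x$ has index $r$.
\end{corollary}
\begin{proof}
The index is at least $r$ by Vinberg's inequality (see \cite{CM10}). Choose a
regular $a$ as in Corollary \ref{cor:complete}(a), and put
$\Lambda=\Lambda(x,a)$. By \eqref{eq:MF} and a count of dimensions, the
orthogonal complement of $\Lambda+\mf g^x$ for the Killing form is
$[x,\Lambda]$. By \eqref{eq:LM} we have $[x,\Lambda]=[a,\Lambda]$. Also
$\mf g^a\subset\Lambda$, since $\nabla P_{i,n_i-1}=\nabla P_i(a)$. Hence
$\dim(\Lambda\cap\mf g^x)=\dim(\Lambda\cap\mf g^a)=r$.

Let $\xi\in\mf g^x$ stabilize the linear form $(a|\,\cdot)$ on $\mf g^x$. Then
$[a,\xi]$ is orthogonal to $\mf g^x$. It is also orthogonal to $\Lambda$,
because $(\xi|[a,\Lambda])=(\xi|[x,\Lambda])=0$. Thus $[a,\xi]\in[a,\Lambda]$,
and $\xi\in\Lambda\cap\mf g^x$. So the stabilizer has dimension at most $r$.
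\end{proof}

\section{Growth, lowest terms and transcendence degree}\label{sec:3}

Let $D$ be a commutative domain with a fixed finite set of generators, and let
$D^{(N)}$ be the span of the products of at most $N$ generators. The
subalgebras considered below need not be finitely generated.

\begin{lemma}\label{lem:growth}
If $A\subset D$ is a subalgebra of transcendence degree $T$, then there are
$c,c'>0$ such that $cN^T\leq\dim(A\cap D^{(N)})\leq c'N^T$ for all $N\geq1$.
\end{lemma}
\begin{proof}
For the lower bound, count the monomials in $T$ independent elements of $A$.
For the upper bound, let $n=\trdeg D$, so that $\dim D^{(N)}=O(N^n)$. Choose
generators $y_1,\dots,y_{n-T}$ which are algebraically independent over $A$.
Multiplication embeds
$(A\cap D^{(N)})\otimes\mb C[y_1,\dots,y_{n-T}]_{\leq N}$ in $D^{(2N)}$, and
the bound follows.
\end{proof}

Given a vector space graded by $\frac12\mb Z_{\geq0}$ and a non-zero element
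$F$ of it, we denote by $\low(F)$ the lowest non-zero homogeneous component of
$F$, and by $\ord F$ its degree. For a subspace $V$, let $\low(V)$ be the span
of the $\low(F)$, $0\neq F\in V$. It is the associated graded space of $V$ for
the filtration by $\ord$. In particular, $\dim\low(V)=\dim V$ if $V$ is
finite-dimensional. The next lemma is an algebraic form of Ziglin's lemma
\cite{Zig82}.

\begin{lemma}\label{lem:ziglin}
Let $D$ be graded by $\frac12\mb Z_{\geq0}$ and let $A\subset D$ be a
subalgebra. Then $\low(A)$ is a subalgebra, and $\trdeg\low(A)\geq\trdeg A$.
\end{lemma}
\begin{proof}
The map $\low$ is multiplicative because $D$ is a domain. Choose the generators
of $D$ homogeneous. Then $\low(A\cap D^{(N)})\subset\low(A)\cap D^{(N)}$, and
we apply Lemma \ref{lem:growth} to $A$ and to $\low(A)$.
\end{proof}

\section{Classical finite \texorpdfstring{$W$}{W}-algebras and generalized
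Mishchenko-Fomenko systems}\label{sec:4}

\subsection{Definition of classical finite \texorpdfstring{$W$}{W}-algebras}

Let $\{e,h,f\}$ be an $\mf{sl}_2$-triple in $\mf g$, possibly zero. Let
$\mf g_j$, $j\in\frac12\mb Z$, be the eigenspaces of $\frac12\ad h$, and let
the depth $d$ be the largest $j$ with $\mf g_j\neq0$. Put
$$
S=f+\mf g^e\,,\qquad \delta=\tfrac12\dim Gf\,.
$$
The group $\mb C^*$ acts on $S$ by $t\cdot s=t^2\Ad(t^h)s$. We say that
$\varphi\in\mb C[S]$ has (conformal) \emph{weight} $\Delta$ if
$\varphi(t\cdot s)=t^{2\Delta}\varphi(s)$. The algebra $\mb C[S]$ is generated
by the functions $u\in\mf g^f\cap\mf g_{-j}$, $j\geq0$, which have weight
$1+j$. So the component of weight $0$ of a function is its value at $f$.

We recall some facts from \cite[\S\S2,3]{GG02}. The action map
$G\times S\to\mf g$ is a submersion. For every $s\in S$, the form $\omega_s$ is
non-degenerate on $[e,\mf g]=(\mf g^e)^\perp$. Its determinant is a polynomial
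on $S$ without zeros, so its inverse matrix is polynomial in $s$. Consequently,
for $\varphi\in\mb C[S]$ there is a unique polynomial map
$\nabla_{\!S}\varphi:S\to\mf g$ such that
$$
(\nabla_{\!S}\varphi|v)=d\varphi(v)\ \text{ for }v\in\mf g^e\,,
\qquad
\omega_s(\nabla_{\!S}\varphi,[e,\mf g])=0\,.
$$

\begin{definition}
The \emph{classical finite $W$-algebra} is $\mb C[S]$ with the Poisson bracket
\begin{equation}\label{eq:bracket}
\{\varphi,F|_S\}(s)=\omega_s(\nabla_{\!S}\varphi,\nabla F)\,,
\qquad \varphi\in\mb C[S]\,,\ F\in\mb C[\mf g]\,.
\end{equation}
\end{definition}

This bracket has weight $-1$. Its symplectic leaves are the components of the
intersections $S\cap\mc O$, and they have dimension $\dim\mc O-2\delta$. The
generic ones have codimension $r$. Hence a Poisson commutative subalgebra of
$\mb C[S]$ has transcendence degree at most
$b(f)=\frac12(\dim\mf g+r)-\delta$.

\subsection{The commutative subalgebras}

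Let $X\subset S$ be a closed irreducible Poisson subvariety which is stable
under $\mb C^*$. The main case is $X=S$. Denote by $R=\mb C[\mf g]$ the algebra
of polynomials in the variable $a$. We extend the weight grading and the
Poisson bracket to $R\otimes\mb C[X]=\mb C[X\times\mf g]$ by declaring $R$ to
be central and of weight $0$. The symbols $\low$ and $\ord$ refer to this
grading. The operators $L_u$, $u\in\mf g$, act only on $R$, and so they
preserve the weight.

\begin{definition}
Let $\mc A(X)=\low(\mc P|_{X\times\mf g})$. For $a\in\mf g$, the
\emph{Mishchenko-Fomenko subalgebra} of $\mb C[X]$ is the graded subalgebra
$$
\mc A_a(X)=\{\varphi(\cdot\,,a)\mid\varphi\in\mc A(X)\}\,.
$$
\end{definition}

\begin{example}\label{ex:cyclic}
For $f=0$, the algebra $\mc A_a(S)$ is generated by the $P_{ik}(\cdot\,,a)$.
For any $f$, write $a=\sum_ja_j$ with $a_j\in\mf g_j$. We have
$P_{ik}(t\cdot s,\Ad(t^h)a)=t^{2(n_i-k)}P_{ik}(s,a)$. Hence a term of $P_{ik}$
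which involves $a_{j_1},\dots,a_{j_k}$ has weight
\begin{equation}\label{eq:weight}
n_i-k-(j_1+\dots+j_k)\,.
\end{equation}
The lowest possible weight is $n_i-k-kd$, and the corresponding component is
$P_{ik}(s,a_d)$. So $\mc A_a(S)$ contains all coefficients of the polynomials
$P_i(s+zE)$, where $E=a_d$.
\end{example}

\begin{proposition}\label{prop:commute}
The algebra $\mc A(X)$ is Poisson commutative. Hence so is $\mc A_a(X)$, for
every $a\in\mf g$.
\end{proposition}
\begin{proof}
Let $F,F'\in\mc P$ have orders $N,N'$ on $X\times\mf g$. The polynomial map
$\xi=\nabla F'-\nabla_{\!S}F'$ on $S\times\mf g$ takes values in $[e,\mf g]$.
By \eqref{eq:inv},
$$
\omega_s(\eta,\xi)=\omega_s(\eta,\nabla F')=L_\eta F'\,,
\qquad\eta\in[e,\mf g]\,.
$$
Since $\omega_s$ has a polynomial inverse on $[e,\mf g]$, the coordinates of
$\xi$ have order at least $N'$ on $X\times\mf g$. By \eqref{eq:bracket},
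\eqref{eq:MF} and \eqref{eq:inv},
$$
\{F',F\}=\omega_s(\nabla F'-\xi,\nabla F)=-L_\xi F\,.
$$
The right-hand side has order at least $N+N'$ on $X\times\mf g$. Therefore the
component of weight $N+N'-1$ of the left-hand side is zero. This component is
$\{\low(F'),\low(F)\}$.
\end{proof}

\subsection{Completeness}

By Lemma \ref{lem:ziglin}, passing to lowest terms loses no transcendence
degree. It remains to bound the loss caused by fixing $a$. For this we use the
following equations on $\varphi\in R\otimes\mb C[X]$:
\begin{align}
L_{\nabla P_{ik}(f,a)}\,\varphi&=0
&&\text{for all }i,k\,,\label{eq:D1}\\
L_u\varphi&=\{u_0,\varphi\}
&&\text{for all }u\in\mf g^f\,.\label{eq:D2}
\end{align}
Here $u_0$ is the component of $u$ in $\mf g_0$.

\begin{lemma}\label{lem:equations}
All elements of $\mc A(X)$ satisfy \eqref{eq:D1} and \eqref{eq:D2}.
\end{lemma}
\begin{proof}
Let $F\in\mc P$ have order $N$ on $X\times\mf g$. By \eqref{eq:inv} and
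\eqref{eq:MF} we have $L_{\nabla P_{ik}(s,a)}F=0$. The component of weight $N$
of this identity is \eqref{eq:D1} for $\low(F)$.

Let $u\in\mf g^f\cap\mf g_{-j}$. By \eqref{eq:bracket} and \eqref{eq:inv} we
have $\{u,F\}=L_{\nabla_{\!S}u}F$. Moreover $(\nabla_{\!S}u)(f)=u$, since
$\omega_f(u,\cdot)=0$. The operator $\{u,\cdot\}$ raises the weight by $j$. So
the component of weight $N$ is \eqref{eq:D2} for $\low(F)$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\mc B\subset R\otimes\mb C[X]$ be a subalgebra of transcendence degree
$T$, whose elements satisfy \eqref{eq:D1} and \eqref{eq:D2}. Then, for generic
$a$, the subalgebra $\{\varphi(\cdot\,,a)\mid\varphi\in\mc B\}$ of $\mb C[X]$
has transcendence degree at least $T-r-\delta$.
\end{lemma}
\begin{proof}
Take a generic point $(s,a)\in X\times\mf g$, and let
$K\subset T_sX\oplus\mf g$ be the common kernel of the differentials of the
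elements of $\mc B$. Then $\dim K=\dim X+\dim\mf g-T$.

Equations \eqref{eq:D1} and \eqref{eq:D2} provide vector fields on
$X\times\mf g$ which annihilate $\mc B$. They show that the projection of $K$
to $\mf g$ contains $[\Lambda(f,a)+\mf g^f,a]$. By Corollary
\ref{cor:complete}(a),
$$
\dim(\Lambda(f,a)+\mf g^f)=\delta+\dim\mf g^f=\dim\mf g-\delta\,.
$$
Since $a$ is regular, the projection of $K$ has dimension at least
$\dim\mf g-\delta-r$. Hence $\dim(K\cap T_sX)\leq\dim X-(T-r-\delta)$. So
$\mc B$ contains $T-r-\delta$ elements whose differentials along $X$ are
independent at $(s,a)$. This is an open condition on $a$.
\end{proof}

We can now prove the main result in the classical case.

\begin{theorem}\label{thm:classical}
Let $f$ be any nilpotent element of a semisimple Lie algebra $\mf g$.
\begin{enumerate}[(a)]
\item For generic $a\in\mf g$, the Poisson commutative subalgebra $\mc A_a(S)$
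has transcendence degree $b(f)$. Hence $\mb C[S]$ is completely integrable.
\item For every symplectic leaf $\Sigma$ of $S$, there are $\frac12\dim\Sigma$
polynomials on $S$ whose restrictions to $\Sigma$ are algebraically independent
and in involution.
\end{enumerate}
\end{theorem}
\begin{proof}
For $X$ as above, let $Z$ be the closure of $GX$. A $G$-invariant function
vanishes on $X\times\mf g$ only if it vanishes on $Z\times\mf g$. So Corollary
\ref{cor:complete}(b) gives
\begin{equation}\label{eq:T}
\trdeg\mc P|_{X\times\mf g}\geq r+\dim\chi(Z)+\delta_Z\,.
\end{equation}
By Lemmas \ref{lem:ziglin}, \ref{lem:equations} and \ref{lem:count}, for
generic $a$ we have
\begin{equation}\label{eq:bound}
\trdeg\mc A_a(X)\geq\dim\chi(Z)+\delta_Z-\delta\,.
\end{equation}
If $X=S$, then $Z=\mf g$, and the right-hand side is
$r+\frac12(\dim\mf g-r)-\delta=b(f)$. This proves (a).

For (b), let $\mc O$ be the orbit containing $\Sigma$, and let $X$ be the
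closure of the union of the leaves $t\cdot\Sigma$, $t\in\mb C^*$. Then $Z$ is
the closure of $\mb C^*\mc O$, and $\delta_Z-\delta=\frac12\dim\Sigma$. If
$\mc O$ is nilpotent, then $\Sigma$ is dense in $X$, and \eqref{eq:bound}
suffices. Otherwise $\dim\chi(Z)=1$ and $\dim X=\dim\Sigma+1$. By
\eqref{eq:bound}, the restriction of $\mc A_a(X)$ to a generic leaf
$t\cdot\Sigma$ then has transcendence degree at least $\frac12\dim\Sigma$.
Since $\mc A_a(X)$ is graded, the same holds for $\Sigma$.
\end{proof}

\subsection{Application to generalized Drinfeld-Sokolov hierarchies}

Let $(f_1,f_2,E)$ be an integrable triple in the sense of \cite{DSJKV21}, with
$E\in\mf g_d$. Such triples exist whenever $f\neq0$ and $d$ is an integer. Put
$\mb K=\mb C((z^{-1}))$, and let $\mf h\subset\mf g\otimes\mb K$ be the
centralizer of the semisimple element $f_1+zE$. It contains $f+zE$. In
\cite[\S4.2]{DSJKV21} the Lax operator is brought to the form
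\begin{equation}\label{eq:dressing}
e^{\ad U(z)}(\partial+f+zE+q)=\partial+f+zE+h(z)\,,
\end{equation}
where $h(z)$ takes values in $\mf h$. The Hamiltonian densities of the
hierarchy are the coefficients of the series $(c|h(z))$, for certain elements
$c$ of the center of $\mf h$.

Evaluation on constant functions $f+q=s\in S$ maps the classical affine
$W$-algebra onto $\mb C[S]$. It takes the $\lambda$-bracket
$\{\cdot\,_\lambda\,\cdot\}_0$, at $\lambda=0$, to the bracket
\eqref{eq:bracket}, see \cite{DSKV16}. So the hierarchy restricts to a family
of Hamiltonian ODEs on $S$, whose Hamiltonians are the values of these
densities.

\begin{theorem}\label{thm:DS}
For every $E\in\mf g_d$, the coefficients of the polynomials $P_i(s+zE)$ lie in
a Poisson commutative subalgebra of $\mb C[S]$ of transcendence degree $b(f)$.
If $E$ belongs to an integrable triple, this subalgebra consists of first
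integrals of all the above ODEs. In particular, these ODEs are Liouville
integrable.
\end{theorem}
\begin{proof}
Choose $a'$ so that $\mc A_{E+a'}(S)$ has transcendence degree $b(f)$. Let
$\epsilon$ be a central variable. The functions
$\varphi(\cdot\,,E+\epsilon a')$, $\varphi\in\mc A(S)$, generate together with
$\epsilon$ a Poisson commutative subalgebra of $\mb C[S][\epsilon]$, of
transcendence degree at least $b(f)+1$. The lowest coefficients in $\epsilon$
of its elements are in involution. By Lemma \ref{lem:ziglin}, applied to the
grading by powers of $\epsilon$, they generate a subalgebra of $\mb C[S]$ of
transcendence degree $b(f)$. It contains the $P_{ik}(\cdot\,,E)$ by Example
\ref{ex:cyclic}.

On constant functions, \eqref{eq:dressing} gives
$P_i(s+zE)=P_i(f+zE+h(z))$. The linear form $(c|\,\cdot)$ is an invariant of
the reductive subalgebra $\mf h$, which has full rank. Hence it is integral
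over the restrictions of the $P_i$ to $\mf h$. So $(c|h(z))$ is algebraic over
the field generated by $\mb K$ and the $P_i(s+zE)$. It is therefore annihilated
by every derivation of $\mb C[S]$ which annihilates the coefficients of the
$P_i(s+zE)$. This applies to $\{\varphi,\cdot\}$, for any $\varphi$ in the
subalgebra just constructed.
\end{proof}

\section{Quantum finite \texorpdfstring{$W$}{W}-algebras and their
integrability}\label{sec:5}

\subsection{Definition of quantum finite \texorpdfstring{$W$}{W}-algebras}

Choose a subspace $\mf l\subset\mf g_{\frac12}$ which is Lagrangian for
$\omega_f$. Put $\mf m=\mf l\oplus\mf g_{\geq1}$, and let $M\subset G$ be the
corresponding unipotent group. By \cite[Lem.2.1]{GG02}, the adjoint action
gives an isomorphism
\begin{equation}\label{eq:GG}
M\times S\simeq f+\mf m^\perp\,.
\end{equation}

Let $U_\hbar$ be the $\mb C[\hbar]$-algebra generated by $\mf g$ with the
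relations $uv-vu=\hbar[u,v]$. We give $\mf g_j$ weight $1-j$ and $\hbar$ weight
$1$. Let $Q$ be the quotient of $U_\hbar$ by the left ideal generated by the
elements $u-(f|u)$, $u\in\mf m$. By the PBW theorem,
$Q=\bigoplus_{\Delta\geq0}Q_\Delta$ is a graded free $\mb C[\hbar]$-module,
with $Q_0=\mb C$ and $Q/\hbar Q=\mb C[f+\mf m^\perp]$. The adjoint action of
$\mf m$ descends to $Q$, and $\mf m\cap\mf g_j$ lowers the weight by $j$. The
invariants form a graded algebra $W_\hbar=Q^{\mf m}$, which acts on $Q$ from
the right.

By \eqref{eq:GG}, we have $H^0(\mf m,Q/\hbar Q)=\mb C[S]$ and
$H^1(\mf m,Q/\hbar Q)=0$, see \cite[\S5]{GG02}. Hence multiplication by $\hbar$
is surjective on $H^1(\mf m,Q)$. The weights of this space are bounded below,
so
\begin{equation}\label{eq:H1}
H^1(\mf m,Q)=0\,,\qquad W_\hbar/\hbar W_\hbar=\mb C[S]\,.
\end{equation}

\begin{definition}
The \emph{quantum finite $W$-algebra} is
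$U(\mf g,f)=W_\hbar/(\hbar-1)W_\hbar$, with the filtration by weight.
\end{definition}

Its associated graded Poisson algebra is $\mb C[S]$ with the bracket
\eqref{eq:bracket}, by \cite[Thm.4.1]{GG02}.

We identify $R$ with the symmetric algebra of $\mf g$, so that $u\in\mf g$ acts
on $R$ by $-L_u$. We shall use the solution of Vinberg's problem in the
following form.

\begin{theorem}[\cite{Ryb06,FFTL10}]\label{thm:rybnikov}
The algebra $R\otimes U_\hbar$ contains pairwise commuting $\mf g$-invariant
elements $\widehat P_{ik}$ which reduce to the $P_{ik}$ modulo $\hbar$. The
element $\widehat P_{ik}$ is homogeneous of degree $k$ in $R$, and of degree
$n_i-k$ in the generators $\mf g$ and $\hbar$ of $U_\hbar$.
\end{theorem}

These elements come from the generators of the Feigin-Frenkel center, which lie
in $U(t^{-1}\mf g[t^{-1}])^{\mf g}$. One applies the equivariant homomorphism
$ut^{-n}\mapsto\delta_{n,1}\,u\otimes1+1\otimes u$ to $R\otimes U(\mf g)$,
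takes the components of degree $k$ in $R$, and homogenizes with $\hbar$.

\subsection{Lowest terms in the quantum case}

The projection $R\otimes U_\hbar\to R\otimes Q$ is the analogue of the
restriction to $f+\mf m^\perp$, but its target is not an algebra. In order to
control products we change the multiplication.

Let $\mc D$ be the smash product of $R$ and $U_\hbar$. This is the space
$R\otimes U_\hbar$, with the relations $up-pu=-\hbar L_up$ for $u\in\mf g$,
$p\in R$. The induced Poisson bracket on
$\mc D/\hbar\mc D=\mb C[\mf g\times\mf g]$ is
\begin{equation}\label{eq:Dbracket}
\{A,A'\}_{\mc D}=\omega_x(\nabla A,\nabla A')-L_{\nabla A}A'+L_{\nabla A'}A\,.
\end{equation}
The $\mf g$-invariant elements of $\mc D$ commute with $U_\hbar$. Hence, for
$A=\sum p_iu_i$ and an invariant $A'=\sum p_j'u_j'$, where $p_i,p_j'\in R$ and
$u_i,u_j'\in U_\hbar$, we have
$$
AA'=\sum p_iA'u_i=\sum p_ip_j'\,u_j'u_i\,.
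$$
Thus the product of invariants in $\mc D$ is opposite to their product in the
algebra $R\otimes U_\hbar$. In particular, the $\widehat P_{ik}$ commute in
$\mc D$.

The quotient of $\mc D$ by the left ideal generated by the $u-(f|u)$,
$u\in\mf m$, is $R\otimes Q$. As for any quantum Hamiltonian reduction, the
space
$$
\mc H=(R\otimes Q)^{\mf m}
$$
of invariants of the diagonal action inherits a product from $\mc D$. The
algebra $\mc H$ contains $W_\hbar$, and it is closed under the bracket
$\{\Phi,\Psi\}=\hbar^{-1}(\Phi\Psi-\Psi\Phi)$. Let
$\widehat{\mc P}\subset\mc H$ be the subalgebra generated by $\hbar$ and the
images of the $\widehat P_{ik}$. It is commutative, and it commutes with
$W_\hbar$.

We grade $R\otimes Q$ by the weight in $Q$, and $\low$ and $\ord$ now refer to
this grading. The component of weight $0$ of $\Theta\in\mc H$ is denoted by
$\varepsilon(\Theta)\in R$. It is obtained by setting $\hbar=0$ and evaluating
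at $x=f$, so $\varepsilon:\mc H\to R$ is an algebra homomorphism.

The next lemma is a graded version of a standard property of translation
functors, cf.\ \cite{Goo11}.

\begin{lemma}\label{lem:expand}
Every $\Phi\in\mc H$ of order $N$ is a finite sum $\Phi=\sum_i\Theta_iw_i$,
where $\Theta_i\in\mc H$ and the $w_i\in W_\hbar$ are homogeneous of weights
$\Delta_i\geq N$. In particular,
$$
\low(\Phi)=\sum_{\Delta_i=N}\varepsilon(\Theta_i)\otimes w_i
\,\in R\otimes W_\hbar\,.
$$
\end{lemma}
\begin{proof}
We have $\Phi\in V\otimes Q$ for some finite-dimensional $\mf g$-submodule
$V\subset R$. Let $V_j$ be the eigenspaces of $\frac12h$ in $V$, and say that
$V_j\otimes Q_\Delta$ has \emph{total weight} $\Delta-j$. The diagonal action
of $\mf m$ is homogeneous for the total weight. So we may assume that $\Phi$ is
homogeneous for it.

Let $p\in V_j$. The $\mf m$-module $V_{>j}$ has a filtration with trivial
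quotients, so $H^1(\mf m,V_{>j}\otimes Q)=0$ by \eqref{eq:H1}. The element
$p\otimes1$ is invariant modulo $V_{>j}\otimes Q$, and it therefore lifts to an
invariant. Taking the component of total weight $-j$, we get
$\widetilde p\in\mc H$ with
$$
\widetilde p\in p\otimes1+\bigoplus_{i>j}V_i\otimes Q_{i-j}\,.
$$

Let $u\in\mf m\cap\mf g_j$, so that $j>0$. The component of weight $N-j$ of the
equation $u\cdot\Phi=0$ is $(1\otimes\ad u)\low(\Phi)=0$. Hence
$\low(\Phi)=\sum p_i\otimes w_i$, where the $w_i\in W_\hbar$ have weight $N$
and the $p_i$ lie in one eigenspace of $V$. The difference
$\Phi-\sum\widetilde p_iw_i$ lies in $\mc H\cap(V\otimes Q)$. It has the same
total weight as $\Phi$, and it is zero or of larger order. As $V$ is
finite-dimensional, only finitely many orders occur in a given total weight.
So we conclude by iteration.
\end{proof}

\begin{proposition}\label{prop:qcommute}
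The elements $\low(\Phi)$, $0\neq\Phi\in\widehat{\mc P}$, commute with each
other in the tensor product of algebras $R\otimes W_\hbar$.
\end{proposition}
\begin{proof}
Let $\Phi=\sum\Theta_iw_i$ and $\Phi'=\sum\Theta'_jw'_j$ be elements of
$\widehat{\mc P}$ of orders $N$ and $N'$, written as in Lemma
\ref{lem:expand}. Since $\Phi'$ commutes with $W_\hbar$,
$$
\Phi\Phi'=\sum_i\Theta_i\Phi'w_i=\sum_{i,j}\Theta_i\Theta'_j\,w'_jw_i\,.
$$
As $\varepsilon$ is a homomorphism, the component of weight $N+N'$ of this
element is $\low(\Phi')\low(\Phi)$. It remains to use $\Phi\Phi'=\Phi'\Phi$.
\end{proof}

For $0\neq\Phi\in\widehat{\mc P}$, divide $\low(\Phi)$ by the largest possible
power of $\hbar$ and then set $\hbar=0$. We denote the result by
$\sigma(\Phi)\in R\otimes\mb C[S]$.

\begin{lemma}\label{lem:qequations}
The elements $\sigma(\Phi)$ satisfy \eqref{eq:D1} and \eqref{eq:D2}.
\end{lemma}
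\begin{proof}
Write $\Phi=\sum\Theta_iw_i$ as in Lemma \ref{lem:expand}, with $N=\ord\Phi$.
If $\Psi\in\mc H$ commutes with $\Phi$, then
\begin{equation}\label{eq:leibniz}
\sum_i\{\Psi,\Theta_i\}w_i+\sum_i\Theta_i\{\Psi,w_i\}=0\,.
\end{equation}
We can compute $\varepsilon\{\Psi,\Theta\}$ by applying \eqref{eq:Dbracket} to
arbitrary representatives of $\Psi$ and $\Theta$, and evaluating at $x=f$.

First let $\Psi$ be the image of $\widehat P_{jk}$. Then the second sum in
\eqref{eq:leibniz} is zero. For $A=P_{jk}$, the first and third terms of
\eqref{eq:Dbracket} cancel by \eqref{eq:inv}. Hence
$\varepsilon\{\Psi,\Theta\}=-L_{\nabla P_{jk}(f,a)}\varepsilon(\Theta)$, and
the component of weight $N$ of \eqref{eq:leibniz} gives
\begin{equation}\label{eq:qD1}
L_{\nabla P_{jk}(f,a)}\low(\Phi)=0\,.
\end{equation}

Next let $u\in\mf g^f\cap\mf g_{-j}$. By \eqref{eq:H1} there is
$\Psi\in W_\hbar$ of weight $1+j$ which reduces to the function $u$ on $S$. Let
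$A\in\mb C[\mf g]$ represent $\Psi$ modulo $\hbar$. By \eqref{eq:GG} we have
$\mf m^\perp=\mf g^e\oplus[\mf m,f]$. The element $\nabla A(f)-u$ is orthogonal
to $\mf g^e$, since $A=u$ on $S$. It is orthogonal to $[\mf m,f]$, since $A$ is
$M$-invariant on $f+\mf m^\perp$ and $[u,f]=0$. So it lies in $\mf m$, and
after changing the representative we have $\nabla A(f)=u$. At $x=f$ the first
and third terms of \eqref{eq:Dbracket} now vanish, and
$\varepsilon\{\Psi,\Theta\}=-L_u\varepsilon(\Theta)$. The operator
$\{\Psi,\cdot\}$ raises the weight in $W_\hbar$ by $j$. So the component of
weight $N$ of \eqref{eq:leibniz} gives
\begin{equation}\label{eq:qD2}
L_u\low(\Phi)=
\begin{cases}
(1\otimes\{\Psi,\cdot\})\low(\Phi)&\text{if }j=0\,,\\
0&\text{if }j>0\,.
\end{cases}
\end{equation}
Equations \eqref{eq:qD1} and \eqref{eq:qD2} are $\mb C[\hbar]$-linear. Dividing
them by a power of $\hbar$ and setting $\hbar=0$ proves the lemma.
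\end{proof}

\subsection{Complete integrability}

For $a\in\mf g$, let $\widehat{\mc A}_a\subset U(\mf g,f)$ be the subalgebra
generated by the elements $\low(\Phi)$, $0\neq\Phi\in\widehat{\mc P}$,
evaluated at $a$ and at $\hbar=1$.

\begin{theorem}\label{thm:quantum}
Let $f$ be any nilpotent element of a semisimple Lie algebra $\mf g$.
\begin{enumerate}[(a)]
\item For every $a\in\mf g$, the subalgebra $\widehat{\mc A}_a$ is commutative.
Each non-zero coefficient of the polynomials $P_i(s+za_d)$ is the symbol of one
of its elements.
\item For generic $a$, it contains $b(f)$ elements with algebraically
independent symbols. Hence $U(\mf g,f)$ is completely integrable.
\item No commutative subalgebra of $U(\mf g,f)$ has transcendence degree larger
than $b(f)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Commutativity follows from Proposition \ref{prop:qcommute}. Whenever
$\sigma(\Phi)(\cdot\,,a)$ is non-zero, it is the symbol of the element of
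$\widehat{\mc A}_a$ defined by $\Phi$. By the invariance and homogeneity in
Theorem \ref{thm:rybnikov}, formula \eqref{eq:weight} also gives the weights of
the terms of $\widehat P_{ik}$. So the image $\Phi$ of $\widehat P_{ik}$ has
$\sigma(\Phi)=P_{ik}(s,a_d)$, provided that this function is not identically
zero. This proves (a).

Let $\mc B\subset R\otimes\mb C[S]$ be the subalgebra generated by all the
$\sigma(\Phi)$, and put $T=b(f)+r+\delta$. By Lemmas \ref{lem:qequations} and
\ref{lem:count}, claim (b) will follow from the inequality $\trdeg\mc B\geq T$.

By \eqref{eq:T} with $X=S$, we can choose $T$ of the functions $P_{ik}$ which
are algebraically independent on $S\times\mf g$. Consider the monomials of
degree at most $n$ in $\hbar$ and the corresponding $\widehat P_{ik}$. Their
images in $\mc H$ are linearly independent. Indeed, $Q$ has no $\hbar$-torsion,
so a linear relation could be divided by a power of $\hbar$ and then reduced to
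a non-trivial relation among the chosen $P_{ik}$. These images therefore span a
subspace $V_n\subset\widehat{\mc P}$ of dimension $\binom{n+T+1}{T+1}$. All
terms of its elements have weight $O(n)$ and degree $O(n)$ in $a$.

Pass from $V_n$ to $\low(V_n)\subset R\otimes W_\hbar$, and then to the
associated graded space for the $\hbar$-adic filtration. Neither step changes
the dimension. The resulting subspace of the polynomial algebra
$R\otimes\mb C[S][\hbar]$ is spanned by elements of the form
$\hbar^l\sigma(\Phi)$. So it lies in $\mc B[\hbar]$, and it consists of
polynomials of degree $O(n)$. By Lemma \ref{lem:growth},
$\trdeg\mc B[\hbar]\geq T+1$. This proves (b).

Finally, suppose that $U(\mf g,f)$ contains $T'$ commuting algebraically
independent elements. The polynomials of degree at most $n$ in them have
filtration degree $O(n)$, and their symbols span a space of dimension
$\binom{n+T'}{T'}$. All these symbols are in involution. By Lemma
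\ref{lem:growth}, they generate a subalgebra of $\mb C[S]$ of transcendence
degree at least $T'$. Hence $T'\leq b(f)$.
\end{proof}

\begin{remark}
Three questions are left open. We do not know whether $\mc A_a(S)$ is a
polynomial algebra for generic $a$. In Theorem \ref{thm:classical}(b) the
system depends on the leaf, and we do not know whether $\mc A_a(S)$ is complete
on all leaves at once. Lastly, the symbols of $\widehat{\mc A}_a$ form a
complete system, but we have not shown that it coincides with $\mc A_a(S)$.
\end{remark}

\end{document}
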